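\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{On cutting a surface glued from polygonal discs into short pairs of pants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\La{\Lambda}
\def\pa{\partial}

\begin{document}
\maketitle
\begin{center}\small
Mathematics Subject Classifications: 57K20, 30F10, 05C10, 05C80, 60C05\\[1ex]
Keywords: surfaces, polygonal discs, pants decompositions, Bers' constant, ribbon graphs, random permutations
\end{center}

\begin{abstract}
Given a surface glued from polygonal discs with $N$ sides in total, we ask how long the curves must be that cut it into pairs of pants. For an arbitrary gluing of triangles we show that curves of length $O(N^{5/6}\ln N)$ suffice. It follows that Bers' constant for closed hyperbolic surfaces of genus $g$ is $O(g^{5/6}\ln g)$, whereas the earlier bounds are linear in $g$. Buser conjectured that the true order is $\sqrt g$. Up to logarithmic factors we prove his bound in two senses. On every surface it holds for the average curve of a suitable decomposition. On the randomly glued surface it holds, with high probability, for all the curves of a suitable decomposition.
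\end{abstract}

\section{Introduction and main results}

This paper concerns the geometry of a closed oriented surface obtained from polygonal discs, with $N$ sides in total, by gluing the sides in pairs. When the pairing is uniformly random, the topology of the surface is known in great detail. Extending work of N.~Pippenger and K.~Schleich \cite{PS} and of A.~Gamburd \cite{Ga}, S.~Chmutov and B.~Pittel \cite{CP} proved the following for arbitrary polygons with at least three sides. The surface is connected with probability $1-O(N^{-1})$, and its number of vertices is asymptotically normal with mean and variance $\ln N$. In particular its genus is of order $N$. The model was proposed, in \cite{PS} and by R.~Brooks and E.~Makover \cite{BM}, as a picture of a typical {\it geometry}. The genus tells how many handles there are, and we ask how hard it is to take them apart.

A closed surface of genus $g\ge 2$ can be cut along $3g-3$ disjoint simple closed curves into {\it pairs of pants}, i.e. spheres with three holes. L.~Bers \cite{Be} proved that on a hyperbolic surface the lengths of these curves can be bounded in terms of $g$ alone. The best such bound $B_g$ is {\it Bers' constant}. P.~Buser \cite[Chapter 5]{Bu} showed that
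\[
\sqrt{6g}-2\le B_g\le 26(g-1),
\]
and conjectured that $B_g=O(\sqrt g)$. The upper bound was lowered to $21(g-1)$ by P.~Buser and M.~Sepp\"al\"a \cite{BS} and to $4\pi(g-1)$ by H.~Parlier \cite{Pa}. F.~Balacheff and H.~Parlier \cite{BP} proved the square-root bound for hyperelliptic surfaces and for punctured spheres; see \cite{BPS} for the total length in those cases. L.~Guth, H.~Parlier and R.~Young \cite{GPY} discovered that on a random surface, either hyperbolic or glued from equilateral triangles, every pants decomposition has total length at least $g^{7/6-\eps}$. For triangulated surfaces, \'E.~Colin de Verdi\`ere, A.~Hubard and A.~de~Mesmay \cite{CHM} constructed curves of length $O(\sqrt{gN})$, which is again linear when $g$ is of order $N$. To our knowledge, no bound $o(g)$ for the longest curve and no bound $o(g^2)$ for the total length has been known, even for random surfaces.

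On a glued surface we draw curves along the edges, and the length of a curve is the number of edges it traverses. We prove three bounds.
\begin{itemize}
\item[\bf(A)] Every surface glued from triangles has a pants decomposition whose curves all have length $O(N^{5/6}\ln N)$. Consequently
\[
B_g=O\bigl(g^{5/6}\ln g\bigr).
\]
\item[\bf(B)] Every glued surface has a pants decomposition of total length $O(N^{3/2}\ln^C N)$, where $C$ is an absolute constant. Consequently every closed hyperbolic surface has one of total length $O(g^{3/2}\ln^C g)$.
\item[\bf(C)] With probability $1-O(N^{-1})$, the surface glued at random from polygons with at most $\sqrt N$ sides each has a pants decomposition whose curves all have length $O(\sqrt N\ln^2N)$.
\end{itemize}
Buser's conjecture itself, on the longest curve on an arbitrary surface, is not settled here.

It is convenient to work in a thin neighborhood of the graph formed by the glued sides. A {\it ribbon surface\/} is a compact oriented surface $H$ together with finitely many disjoint properly embedded arcs, the {\it rungs}, that cut it into discs, the {\it nodes}. Its {\it core\/} is the graph with a vertex in each node and an edge across each rung, so that $H$ is a thickening of its core. The boundary circles of $H$ are its {\it holes}. The {\it length\/} of a curve, an arc or a hole is the number of times it meets the rungs. The {\it perimeter\/} $|\pa H|$ is the total length of the holes, which is twice the number of rungs. For a glued surface the holes are the polygons and the perimeter is $N$.

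A ribbon surface is encoded by the same two permutations as a gluing in \cite{CP}. Choose a point, called a {\it corner}, between every two consecutive ends of rungs on $\pa H$. Let $\alpha$ send each corner to the next one along its hole. On the way from $x$ to $\alpha x$ we pass the end of one rung, {\it the rung of\/} $x$; let $\beta x$ be the other corner with the same rung. To {\it open\/} a rung is to cut $H$ along it. This deletes an edge of the core, and it replaces $\alpha$ by $\alpha\cdot(x\ \,\beta x)$, so that it either merges two holes or splits one. Opening all the rungs leads from $\alpha$, whose cycles are the polygons, to $\gamma=\alpha\beta$, whose cycles are the vertices.

For example, a square with its opposite sides glued has $\alpha=(1234)$ and $\beta=(13)(24)$. Opening the first rung gives $(14)(23)$. This describes an annulus, whose two holes each follow the remaining edge around the torus. Opening the second rung gives $\gamma=(1432)$, a disc around the only vertex. The distribution of the final permutation $\gamma$ was found in \cite{CP}. Our problem is to keep the holes short at all the intermediate times.

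In Section \ref{s:open} we collect the simple facts about opening rungs, including the classical linear bound and a pigeonhole lemma. In Section \ref{s:long} we prove (A), Theorem \ref{t:long}. The rungs are opened in a small number of large batches, each affecting only a few short stretches of the boundary. These stretches are then closed up inside a subsurface that was set aside in advance, and that has enough handles to hold a mirror image of the pattern they form. In Section \ref{s:total} we prove (B), Theorem \ref{t:total}, by using the batches recursively. In Section \ref{s:rand} we prove (C), Theorem \ref{t:rand}, by revealing the random gluing gradually. In Section \ref{s:hyp} we pass to hyperbolic metrics.

\section{Opening the rungs}\label{s:open}

All curves are simple, closed and transversal to the rungs, and the curves of a family are disjoint. Let $\mu(H)$ be the sum of $-\chi$ over the components of $H$ with negative Euler characteristic $\chi$. Clearly $\mu(H)\le|\pa H|/2$.

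If we cut $H$ along curves of positive length, the pieces are again ribbon surfaces. Their rungs are the pieces of the old rungs, and lengths do not change. A curve of length zero bounds a disc inside a node. Whenever we treat the pieces as ribbon surfaces we drop such curves; this changes no perimeter and does not increase $\mu$ of any piece.

A {\it pants system\/} is a family of curves that cuts the surface into spheres with at most three holes. We may prune it by removing first the curves that bound discs, innermost first, and then the curves that bound annular pieces, one at a time. What remains is a pants system with at most $3\mu/2$ curves. On a closed surface of genus at least $2$ it is a pants decomposition. If a closed surface is obtained from $H$ by attaching discs and annuli to the holes, then a pants system of $H$, together with the holes, is a pants system of that surface. So it suffices to construct short pants systems on ribbon surfaces.

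Let $E_1,\dots,E_T$ be disjoint sets of rungs, called {\it batches}. For $0\le t\le T$ let $H_t$ be obtained from $H$ by removing a thin open neighborhood of $\pa H$ and of the rungs in $E_1\cup\dots\cup E_t$. We let the neighborhoods grow with $t$, so that each $H_t$ lies in the interior of the previous one. Thus $H_t$ is $H$ with the first $t$ batches opened; the other rungs are {\it intact}. The boundary $\pa H_t$ passes each corner once, in the order given by the permutation
\[
\alpha_t=\alpha\cdot\prod_{\text{opened rungs}}(x\ \,\beta x).
\]
The part of $\pa H_t$ from $x$ to $\alpha_tx$ is the {\it step\/} of $x$. It has length $1$ if the rung of $x$ is intact, and length $0$ otherwise. A part of $\pa H_t$ {\it carries\/} the corners whose steps it contains. The $t$-th {\it layer\/} is the closure of $H_{t-1}\setminus H_t$. It is a thickening of the graph $\Theta_t$ that consists of a parallel copy of $\pa H_{t-1}$ and a chord along each rung of $E_t$.

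The first lemma is the combinatorial form of the linear bound of Bers and Buser.

\begin{Lemma}\label{l:lin}
If each batch is a single rung, then the curves of $\pa H_0,\dots,\pa H_T$ cut $H$ into annuli, pairs of pants and $H_T$. If all the rungs are opened, these curves form a pants system. In particular, $H$ has a pants system with at most $3\mu(H)/2$ curves, each of length at most $|\pa H|$.
\end{Lemma}

\begin{proof}
Each layer consists of annuli and one component with $\chi=-1$. That component has at least two boundary circles, so it is a pair of pants. When all the rungs are opened, $H_T$ consists of discs. Finally $|\pa H_t|\le|\pa H|$, and we can prune.
\end{proof}

An {\it interval\/} of a permutation is a set of consecutive elements of one of its cycles.

\begin{Lemma}\label{l:pig}
Let $q,\La$ be positive integers with $q\La\ge|\pa H|$. Let $E$ be a set of rungs and $\pi$ a permutation of the corners. There is a set $A$ of at most $2\La$ corners, consisting of whole cycles of $\pi$ and at most four intervals of $\pi$, that contains both corners of at least $|E|/q^2$ rungs of $E$.
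\end{Lemma}

\begin{proof}
List the cycles of $\pi$ one after another, and cut the list into at most $q$ blocks of at most $\La$ corners. Each block consists of whole cycles and at most two intervals. Each rung determines a pair of blocks, possibly equal. Let $A$ be the union of the most popular pair.
\end{proof}

We shall also use Chernoff's bound in the following form. If $X$ is a sum of independent random variables with values in $[0,1]$, then
\begin{equation}\label{chern}
\text{P}(X\ge x)\le 2^{-x},\qquad x\ge 6\,\text{E}[X].
\end{equation}

\section{The longest curve}\label{s:long}

\begin{Theorem}\label{t:long}
Let $H$ be a ribbon surface of perimeter $N\ge2$ whose holes have length at most $\ell$. Then $H$ has a pants system in which every curve has length
\[
O\bigl(N^{5/6}\ell^{1/6}\ln N\bigr),
\]
the implied constant being absolute.
\end{Theorem}

\noindent{\bf Note.\/} For $\ell=3$ this is (A). Some dependence on $\ell$ is necessary. If a single polygon is glued like an octagon with subdivided sides, then every non-contractible curve has length at least $N/8$.

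\medskip
We need two topological lemmas. The first is standard.

\begin{Lemma}\label{l:handles}
Let $H$ be a connected ribbon surface of genus $g$, let $Y$ be a spanning tree of its core, and let $h\le g$. There are edges $a_1,b_1,\dots,a_h,b_h$ outside $Y$ with the following properties. For each $j\le h$ the thickening $U_j$ of $Y\cup\{a_1,b_1,\dots,a_j,b_j\}$ has genus $j$ and a single hole. For $j\geq1$, the ends of $a_j$ and $b_j$ alternate along the hole of $U_{j-1}$.
\end{Lemma}

\begin{proof}
$U_0$ is a disc. Given $U_{j-1}$, we recover $H$ by attaching bands along its hole. If no two of the bands alternated, $H$ would have genus $j-1<g$. Attaching two alternating bands raises the genus by one and leaves a single hole.
\end{proof}

The second lemma is a version of S.~Negami's bound \cite{Ne} on the number of crossings between two graphs embedded in the same surface. We need it arc by arc and with the boundary fixed, so we give a proof.

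\begin{Lemma}\label{l:route}
Let $F$ and $W$ be connected ribbon surfaces of the same genus $h$, each with a single hole, and let $W$ have $w$ rungs. Let $\varphi:\pa F\to\pa W$ be a homeomorphism that takes no end of a rung to an end of a rung. Then $\varphi$ extends to a homeomorphism $F\to W$ that takes every rung of $F$ to an arc of length at most $(4h+6)w$.
\end{Lemma}

\begin{proof}
Orient $F$ so that $\varphi$ respects the boundary orientations. Choose $p\in\pa F$ such that neither $p$ nor $\varphi(p)$ is the end of a rung.

Apply Lemma \ref{l:handles} to $F$. By Euler's formula the $2h$ edges it provides are all the edges outside the tree. Open their rungs in the batches $\{a_h,b_h\},\dots,\{a_1,b_1\}$. This divides $F$ into a collar of $\pa F$, $h$ layers, and a central disc. Each layer is a collar of its inner boundary with two alternating bands attached. Join $p$ to the central disc by an arc $\rho$ that stays in one node and crosses each layer once. Cut the outer collar and all the layers along $\rho$, and cut each layer across its two bands, parallel to their rungs. We obtain $h+2$ discs, which we call {\it cells}. The new cuts miss the rungs. So each rung falls into at most $2h+3$ pieces, at most two in each cell. Do the same in $W$, starting from $\varphi(p)$.

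Read from $\rho$, the feet of the two bands come in the same alternating order in every layer. Hence any homeomorphism between the inner boundaries of corresponding layers that respects orientation and the point on $\rho$ extends over the layers, respecting the cuts. Starting from the central discs and working outwards, we get a homeomorphism $F\to W$ that carries cells to cells. The outer collar becomes a disc when cut along $\rho$, so there we can make the map agree with $\varphi$ on $\pa F$. We may assume that, on the boundaries of the cells, no point of a rung goes to a point of a rung.

Consider a cell of $W$. It contains at most $2w$ pieces of rungs of $W$, and they are disjoint arcs. Identify the cell with a round disc in which they are straight chords. The images of the pieces of rungs of $F$ are also disjoint arcs. So, changing the homeomorphism only inside the cell, we can make them straight chords too. Each of them then has length at most $2w$, and a whole rung has length at most $(2h+3)\cdot 2w$.
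\end{proof}

The main step treats the surfaces whose core has small radius.

\begin{Proposition}\label{p:core}
Let $N$ be sufficiently large, let $\La\le N$ and $D$ be positive integers, and put $q=\lceil N/\La\rceil$. Let $H$ be a connected ribbon surface of perimeter at most $N$, whose holes have length at most $\La$, and whose core has a rooted spanning tree $Y$ of depth at most $D$. Then some family of curves cuts $H$ into pieces, each of perimeter
\[
O\bigl(\La+q^4D\ln^5N\bigr).
\]
\end{Proposition}

\begin{proof}
We may assume that $H$ has a rung. Let $g$ be its genus, and put
\[
h_*=\lceil C_0\,q^2\ln^2N\rceil,\qquad h=\min(g,h_*).
\]
The absolute constant $C_0$ will be fixed in Step 5; the constants in Steps 1, 2 and 4 do not depend on it. Let $U$ be the subgraph of the core formed by $Y$ and the $2h$ edges given by Lemma \ref{l:handles}. The rungs of $U$ are never opened. Let $E$ be the set of all the other rungs.

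\medskip\noindent{\it Step 1: the batches.\/}
At time $t$ apply Lemma \ref{l:pig} to $\alpha_{t-1}$ and to the intact rungs of $E$, and call the resulting set $A_t$. Let $E_t$ consist of the intact rungs of $E$ with both corners in $A_t$. Each batch removes at least the fraction $q^{-2}$ of what is left of $E$. So all of $E$ is opened after $T$ batches, where
\begin{equation}\label{T}
T\le q^2\ln N+1,\qquad T\le N.
\end{equation}
The last surface $H_T$ is a thickening of $U$.

\medskip\noindent{\it Step 2: the marks.\/}
There is a nonempty set $Z$ of corners, called {\it marks}, such that:
\begin{itemize}
\item[(i)] for every $t$, every interval of $\alpha_t$ with $\La$ corners contains a mark;
\item[(ii)] each set $A_t$ and each hole of $H$ has $O(\ln N)$ marks, and $|Z|=O(q\ln N)$.
\end{itemize}
Indeed, mark the corners independently with probability $\min(1,4\La^{-1}\ln N)$. There are at most $N(N+1)$ intervals in (i), and each is unmarked with probability at most $N^{-4}$. By \eqref{chern}, a set of at most $2\La$ corners gets $48\ln N$ or more marks with probability at most $N^{-4}$. We apply this to the sets $A_t$, to the holes, and to $q$ sets of at most $\La$ corners that cover all the corners. So (i) and (ii) hold with positive probability. If $Z$ is empty we add one corner to it.

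\medskip\noindent{\it Step 3: the hub.\/}
Let $G\subset U$ consist of the $2h$ chosen edges and of the paths in $Y$ from the root to their ends and to the nodes of the marks. For each mark $z$ draw a {\it finger}. This is an arc inside the node of $z$ that starts at the vertex of the core, crosses each of $\pa H_T,\dots,\pa H_0$ once as it passes $z$, and stops just before $\pa H$. The fingers are disjoint except at their starting points.

The {\it hub\/} $W$ is a thin neighborhood of $G$ and the fingers. Since $U$ is $G$ with trees attached, $W$ has genus $h$ and a single hole. It is a ribbon surface with one rung for each edge of $G$, and its number of rungs is
\begin{equation}\label{w}
w\le 2h+(4h+|Z|)D=O(h_*D).
\end{equation}

\medskip\noindent{\it Step 4: the regions.\/}
Outside the interior of $W$, the curves of $\pa H_0,\dots,\pa H_T$ fall into {\it strands}, which run from one mark to the next and have both ends on $\pa W$, and {\it loops}, which are the curves that pass no mark. By (i), every strand and every loop carries at most $\La$ corners, and so has length at most $\La$. Every strand carries exactly one mark, its first corner.

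The strands and loops cut the complement of $W$ into {\it regions}. We claim that
\begin{equation}\label{reg}
\parbox{0.82\textwidth}{\it the boundary of each region contains $O(\ln N)$ strands, and the strands, loops and holes in it have total length at most $20\La$.}
\end{equation}
There are three kinds of regions.

A region outside $H_0$ lies between a hole of $H$ and its copy in $\pa H_0$. Here \eqref{reg} follows from (ii) and the bound on the holes.

Inside $H_T$, the complement of a neighborhood of $G$ is an annulus. The fingers cut it into discs, each of which has a single strand on its boundary.

It remains to consider the $t$-th layer. Call a strand or loop of $\pa H_{t-1}$ {\it active\/} if it carries a corner of $A_t$. An inactive one is not affected by opening $E_t$. It reappears in $\pa H_t$, and the region between the two copies is a thin strip or annulus, which satisfies \eqref{reg}. Call the other strands and loops of $\pa H_t$ {\it new}. Together they carry the same corners as the active ones.

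If an active strand or loop carries a corner outside $A_t$, then it also carries the first or last corner of one of the four intervals in $A_t$. So there are at most eight such strands and loops. Hence the active strands and loops carry at most $2\La+8\La$ corners in all, and there are at most $|Z\cap A_t|+8=O(\ln N)$ active strands. Counting marks, there are equally many new strands. The remaining regions of the layer border only active and new strands and loops, each at most once. This proves \eqref{reg}.

\medskip\noindent{\it Step 5: the mirror.\/}
Let $P$ be a thin neighborhood, in the complement of the interior of $W$, of the union of $\pa W$ and all the strands. It is an annulus with one band for each strand. We claim that the genus of $P$ is at most $h$.

A band parallel to an earlier one does not change the genus, and any other band raises it by at most one. Every strand is parallel to a strand of $\pa H_0$ or to a new strand. So by \eqref{T} and Step 4 the genus of $P$ is at most
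\[
|Z|+O(T\ln N)=O(q^2\ln^2N).
\]
We fix $C_0$ so that this is at most $h_*$. That proves the claim if $h=h_*$. If $h=g$, then the complement of $W$ has genus $0$, and so does $P$.

Each boundary circle of $P$ other than $\pa W$ runs alternately along strands and along segments of $\pa W$, and it lies in a single region. Form an abstract surface $F$ by capping each of these circles with a disc, and then adding handles to one of the caps until the genus is exactly $h$. The only hole of $F$ is $\pa W$. The strands cut $F$ into pieces, one for each cap. Adding some arcs in the piece with the extra handles, we make $F$ a ribbon surface that has all the strands among its rungs.

By Lemma \ref{l:route}, the identity map of $\pa W$ extends to a homeomorphism $\varphi:F\to W$ such that, for every strand $s$, the arc $\varphi(s)$ has length at most
\[
(4h+6)w=O(h_*^2D).
\]

\medskip\noindent{\it Step 6: closing the strands.\/}
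The strand $s$ lies outside $W$, the arc $\varphi(s)$ lies inside $W$, and they have the same endpoints. So the sets $s\cup\varphi(s)$ are simple closed curves, disjoint from one another and from the loops. Cut $H$ along all these curves and along the loops.

The arcs $\varphi(s)$ cut $W$ into the images of the pieces of $F$. Such an image meets $\pa W$ in precisely the segments followed by one boundary circle of $P$, and so it is attached to just one region. Therefore each piece of $H$ consists of a single region and some pieces of $W$. Its boundary consists of the loops and holes of that region, and of a copy of $s\cup\varphi(s)$ for each strand $s$ on the boundary of the region. By \eqref{reg} its perimeter is at most
\[
20\La+O(\ln N)\cdot O(h_*^2D)=O\bigl(\La+q^4D\ln^5N\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:long}]
We may assume that $\ell\le N$. Put
\[
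\La=\lceil N^{5/6}\ell^{1/6}\ln N\rceil,\qquad q=\lceil N/\La\rceil,\qquad \eps=\frac{\La}{N\ell}.
\]
If $N$ is bounded or $\La\ge N$, then Lemma \ref{l:lin} suffices. So let $N$ be large and $\ell\le\La<N$.

We reduce the radius by the ball-growing argument of B.~Awerbuch \cite{Aw}. Pick a vertex of the core, and let $m_r$ be the number of edges with both ends in the ball of radius $r$ around it. Take the first $r\ge1$ for which at most $\eps m_r$ edges leave the ball. Until then $m_{r+1}>(1+\eps)m_r$, so $r=O(\eps^{-1}\ln N)$. Delete the edges that leave the ball, set the ball aside, and repeat in the rest of the graph. In all we delete at most $\eps N/2$ edges. Each remaining component has a spanning tree of depth at most $D=O(q\ell\ln N)$.

Open the rungs of the deleted edges one at a time. They meet holes of total length at most $\eps N\ell=\La$, and the other holes do not change. So no hole ever becomes longer than $\La$. By Lemma \ref{l:lin}, curves of length at most $\La$ cut $H$ into annuli, pairs of pants, and components to which Proposition \ref{p:core} applies. It cuts those components into pieces of perimeter
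\[
O\bigl(\La+q^5\ell\ln^6N\bigr)=O(\La).
\]
Applying Lemma \ref{l:lin} to each piece completes the proof.
\end{proof}

\section{Total length}\label{s:total}

Lemma \ref{l:lin} gives a pants system of total length $O(\mu N)$. We replace $\mu$ by roughly $\sqrt\mu$, with no assumption on the holes.

\begin{Theorem}\label{t:total}
There is an absolute constant $C$ such that every ribbon surface $H$ with perimeter $N$ and $\mu(H)=\mu$ has a pants system of total length
\[
O\bigl(N\sqrt\mu\,\ln^C(\mu+2)\bigr).
\]
\end{Theorem}

\begin{proof}
For real $m\ge0$ let $c(m)$ be the least number such that every ribbon surface $H$ with $\mu(H)\le m$ has a pants system of total length at most $c(m)|\pa H|$. The function $c$ is nondecreasing, and $c(m)\le3m/2$ by Lemma \ref{l:lin}. We claim that, for an absolute constant $C_1$ and all large $m$,
\begin{equation}\label{rec}
c(m)\le c(m/2)+C_1m^{1/4}\bigl(1+c(C_1\sqrt m)\bigr).
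\end{equation}

It is enough to consider a connected $H$ with $m/2<\mu(H)\le m$. Its perimeter $N$ exceeds $m$. Put
\[
q=\lceil m^{1/4}\rceil,\qquad \La=\lceil N/q\rceil\le 2N/q,\qquad s=\lceil m/(2q^2)\rceil .
\]
Let $E$ be the set of the $\mu(H)+1$ rungs outside some spanning tree. As long as more than $m/2$ rungs of $E$ are intact, Lemma \ref{l:pig}, applied to $\alpha_{t-1}$, gives a set $A_t$ that contains both corners of at least $s$ of them. Let the batch $E_t$ consist of exactly $s$ such rungs. We stop after $T\le(m+1)/s\le4q^2$ batches, and then $\mu(H_T)\le m/2$.

Recall that the $t$-th layer is a thickening of the graph $\Theta_t$. Let $\Theta_t'\subset\Theta_t$ consist of the steps of the corners in $A_t$ and of all the chords. Both ends of each chord lie on such steps. So $\Theta'_t$ is obtained from $\Theta_t$ by removing some whole circles that have no chords, and at most four gaps between intervals. Let $R_t$ be a thin neighborhood of $\Theta_t'$ inside the layer. Since $\Theta_t'$ is made of arcs, circles and $s$ chords, and meets the rungs at most $|A_t|$ times,
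\[
\mu(R_t)\le s,\qquad |\pa R_t|\le2|A_t|\le 8N/q.
\]

Cut $H$ along $\pa R_1,\dots,\pa R_T$ and $\pa H_T$. These curves have total length at most $33qN$. Let $J$ be what is left of $H$ when $R_1,\dots,R_T$ and $H_T$ are removed, so that $|\pa J|\le34qN$. The part of $J$ in the $t$-th layer consists of annuli, with one band attached for each gap. The part of $J$ outside $H_0$ consists of annuli. These parts are glued together along whole circles. So every component of $J$ has $\chi\le0$, and $\chi(J)\ge-4T$. Thus $\mu(J)\le16q^2$.

Taking best pants systems in $H_T$, in the $R_t$ and in $J$, we get a pants system of $H$ of total length at most
\[
N\bigl(33q+c(m/2)+32q\,c(s)+34q\,c(16q^2)\bigr).
\]
Since $s$ and $q^2$ are $O(\sqrt m)$, this proves \eqref{rec}.

Now let $b(m)=1+\sup_{1\le x\le m}c(x)/\sqrt x$, which is finite. Dividing \eqref{rec} by $\sqrt m$ and taking suprema, we get for large $m$
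\[
b(m)\le 2^{-1/2}\,b(m)+C_2\,b(C_1\sqrt m),
\]
with an absolute constant $C_2$. Hence $b(m)\le 4C_2\,b(m^{2/3})$ for large $m$. After $O(\ln\ln m)$ iterations the argument of $b$ is bounded, and so $b(m)=O(\ln^Cm)$.
\end{proof}

\noindent{\bf Note.\/} Since $\mu\le N/2$, this gives (B) for glued surfaces. For the random triangulated surfaces of \cite{GPY}, the least total length therefore lies between $N^{7/6-\eps}$ and $N^{3/2}\ln^CN$, up to constants.

\section{Random surfaces}\label{s:rand}

In the model of \cite{CP} we may fix $\alpha$ and choose $\beta$ uniformly at random among the involutions without fixed points. Here no hub is needed: a hole much longer than $\sqrt N$ is likely to contain both corners of a rung that splits it into two comparable parts. The difficulty is that each search for such a rung biases the rest of the gluing. We deal with this by examining all pairs of corners to nearly the same extent.

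\begin{Theorem}\label{t:rand}
Suppose that all cycles of $\alpha$ have length at most $\sqrt N$, and that $\beta$ is uniformly random. With probability $1-O(N^{-1})$, uniformly in $\alpha$, the corresponding ribbon surface has a pants system in which every curve has length $O(\sqrt N\ln^2N)$.
\end{Theorem}

\begin{proof}
By Lemma \ref{l:lin} it suffices to open all the rungs, one at a time, so that the holes always have length $O(\sqrt N\ln^2N)$. Call a corner {\it live\/} while its rung is intact. The length of a hole of the current surface is its number of live corners. The cyclic order of the live corners on the holes is determined by the rungs opened so far.

\medskip\noindent{\it Revealing the gluing.\/}
Give the rungs independent exponential {\it thresholds\/} with mean $1$. Each pair $\{x,y\}$ of live corners has a {\it level\/} $\theta_{xy}$, initially $0$. We may {\it raise\/} any pairs we like, increasing their levels at unit speed. When the level of a pair $\{x,\beta x\}$ reaches the threshold of its rung, the rung is revealed and we open it at once. Nothing else is revealed.

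Given the history, the restriction of $\beta$ to the $m$ live corners is a random perfect matching, with probabilities proportional to $\prod e^{-\theta_{xy}}$, the product being over the matched pairs. The remaining parts of the thresholds are again independent exponentials. Suppose that all the levels lie in an interval of length $2$. Exchanging two corners $y,y'\ne x$ alters at most two pairs of the matching, and so changes its weight by a factor of at most $e^4$. Therefore
\begin{equation}\label{rate}
\frac{e^{-4}}{m-1}\le \text{P}(\beta x=y\mid\text{history})\le\frac{e^{4}}{m-1}.
\end{equation}
This conditional probability is the rate at which the pair $\{x,y\}$, while being raised, is revealed as a rung.

\medskip\noindent{\it The procedure.\/}
Let $K_1,K_2$ be absolute constants to be chosen, and put
\[
L=\sqrt{K_1K_2N}\,\ln N,\qquad q=\lceil N/L\rceil,\qquad r=\lceil4q\ln N\rceil.
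\]
There are $\lceil2\ln N\rceil$ phases, each of $r$ rounds. At the start of a round all holes have length at most $L$. A round of phase $j$ has three parts.
\begin{itemize}
\item[(a)] Put the holes into $q$ bags, independently and uniformly at random.
\item[(b)] For each pair of corners in a common bag, if it is still live and its level is below $j$, raise it to level $j$.
\item[(c)] While some hole has length $k>L$, perform a {\it search\/} in it. Call a pair of its live corners {\it far\/} if their cyclic distance, counted in live corners, is at least $k/4$. Raise all its far pairs simultaneously until a rung is revealed.
\end{itemize}
We stop and declare a failure as soon as one of the following happens:
\begin{itemize}
\item[(F1)] a bag receives more than $6L\ln N$ live corners;
\item[(F2)] a phase ends, and some live pair has not been in a common bag during it;
\item[(F3)] a search lasts for time $K_1NL^{-2}\ln N$;
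\item[(F4)] some pair is about to be raised in more than $K_2\ln N$ searches of one phase.
\end{itemize}

Before a failure, the searches of one phase add at most $K_1K_2NL^{-2}\ln^2N=1$ to any level. By induction on $j$, the levels of all live pairs lie in $[j-1,j+1]$ during phase $j$, and in $[j,j+1]$ at its end. So \eqref{rate} holds up to the first failure.

In part (b) each hole consists of corners from a single bag, and in part (c) holes only split. So in the absence of failures no hole is ever longer than $6L\ln N$. Moreover, every rung with threshold at most $2\ln N$ is opened by the end. With probability at least $1-N^{-1}$ these are all the rungs. It remains to show that a failure has probability $O(N^{-1})$.

\medskip\noindent{\it The failures.\/}
The expected load of a bag is at most $L$, and each hole contributes at most $L$. By \eqref{chern} a given bag causes (F1) with probability at most $N^{-4}$. There are $O(N)$ bags in the whole procedure.

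In each round a given live pair lands in a common bag with conditional probability at least $1/q$. So it causes (F2) in a given phase with probability at most $(1-1/q)^r\le N^{-4}$. There are $O(N^2\ln N)$ choices of a pair and a phase.

Consider a search in a hole of length $k>L$, and a far pair $\{x,y\}$ in it. Number the live corners cyclically, in a suitable direction, so that $x=0$ and $k/4\le y\le k/2$. Every pair $\{u,v\}$ with
\[
0<u<k/4,\qquad k/2<v<3k/4
\]
is far. If it is opened as a rung, then it {\it separates\/} $x$ from $y$, i.e. puts them on different holes. For large $N$ there are at least $k^2/20$ such pairs. By \eqref{rate}, the search ends at rate at least $e^{-4}L^2/(20N)$. Taking $K_1=60e^4$, a given search causes (F3) with probability at most $N^{-3}$, and there are at most $N$ searches.

Since the hole has at most $k^2/2$ pairs, \eqref{rate} also shows that the rung found by the search separates $x$ from $y$ with conditional probability at least $e^{-8}/10$. Now fix a pair and a phase. Let $M$ be the number of rounds of the phase in which the two corners start on different holes and land in a common bag. Then $M$ is dominated by a binomial variable with parameters $r$ and $1/q$. By \eqref{chern}, $M<30\ln N$ with probability $1-O(N^{-4})$. Between any two searches that separate the pair there must be such a round, so at most $M+1$ searches separate it.

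On the other hand, let $K_2$ be large enough. By the lower-tail bound for the binomial distribution, the probability that $\lfloor K_2\ln N\rfloor$ searches raising the pair are completed, and at most $30\ln N+1$ of them separate it, is $O(N^{-4})$. So a given pair causes (F4) in a given phase with probability $O(N^{-4})$.

Summing these bounds, a failure has probability $O(N^{-1})$.
\end{proof}

If every polygon has at least three sides, the genus of a connected gluing with $V$ vertices is at least $N/12-V/2$. So the results of \cite{CP} quoted in the introduction give

\begin{Corollary}\label{c:rand}
Let each polygon have between $3$ and $\sqrt N$ sides. With probability tending to $1$, the random surface is connected, has genus $g\ge N/13$, and has a pants decomposition in which every curve has length $O(\sqrt g\,\ln^2g)$.
\end{Corollary}

\section{Hyperbolic surfaces}\label{s:hyp}

We use Buser's triangulation theorem \cite[Theorem 4.5.2]{Bu}. A {\it trigon\/} is either a geodesic triangle, or an annulus bounded by a simple closed geodesic on one side and by two geodesic arcs on the other. In both cases it has three sides.

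\begin{Theorem}[Buser]\label{t:buser}
Every closed hyperbolic surface of genus $g\ge2$ has a triangulation by trigons, each with area at least $0.19$ and with sides of length at most $\ln4$.
\end{Theorem}

We also use the standard fact that the curves of a topological pants decomposition tighten to disjoint simple closed geodesics, which again form a pants decomposition.

\begin{Theorem}\label{t:hyp}
Every closed oriented hyperbolic surface of genus $g\ge2$ has a geodesic pants decomposition in which every curve has length $O(g^{5/6}\ln g)$. It also has one of total length $O(g^{3/2}\ln^Cg)$. The constants are absolute.
\end{Theorem}

\begin{proof}
The surface has area $4\pi(g-1)$, so Theorem \ref{t:buser} gives $O(g)$ trigons. Consider the graph formed by their sides, each closed geodesic side being a loop at one vertex. A thin neighborhood of this graph is a ribbon surface $H$, possibly disconnected, with perimeter $O(g)$ and holes of length at most $3$. The complement of $H$ consists of discs and annuli. A curve of length $k$ in $H$ is homotopic to a closed walk along $k$ sides, whose hyperbolic length is at most $k\ln4$.

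Take the pants system of $H$ given by Theorem \ref{t:long} or by Theorem \ref{t:total}. Add the holes, prune, and replace the remaining curves by geodesics.
\end{proof}

\noindent{\bf Note.\/} In the second decomposition, all but any fixed fraction of the $3g-3$ curves have length $O(\sqrt g\,\ln^Cg)$.

\medskip
Finally, let the polygons be equilateral triangles with unit sides. The glued surface is then a Riemann surface. With its hyperbolic metric it is the compact random surface of Brooks and Makover \cite{BM}.

\begin{Corollary}\label{c:BM}
With probability tending to $1$, the Brooks--Makover surface has a geodesic pants decomposition in which every curve has length $O(\sqrt g\,\ln^3g)$, where $g$ is its genus.
\end{Corollary}

\begin{proof}
By Corollary \ref{c:rand} it suffices to show that every edge has hyperbolic length $O(\ln N)$. Consider a vertex of degree $d\le N$. The $d$ open sectors of radius $\sqrt3/2$ at this vertex form a flat cone, which maps holomorphically into the surface. The cone is conformally the unit disc, a point at distance $\rho$ from the vertex corresponding to $|z|=(2\rho/\sqrt3)^{6/d}$. Half of an edge becomes a radial segment from $0$ to $|z|=3^{-3/d}$, whose Poincar\'e length is $O(\ln(d+1))$. By the Schwarz--Pick lemma its hyperbolic length on the surface is no larger.
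\end{proof}

Thus the randomly glued surfaces, for which \cite{GPY} ruled out very short decompositions, satisfy Buser's bound up to a power of the logarithm. For arbitrary surfaces the exponent of $B_g$ now lies between $1/2$ and $5/6$. Much of the remaining loss comes from the factor $h$ in Lemma \ref{l:route}. If that factor could be removed, the proof of Theorem \ref{t:long} would give the exponent $3/4$.

\end{document}
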